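\documentclass[11pt]{amsart}
\usepackage[text={475pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}

\begin{document}

\title{The Rechester--Rosenbluth Law for Random Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

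\begin{abstract}
Rechester and Rosenbluth predicted in 1978 that the effective heat conductivity across a chaotic magnetic field decays only like the inverse logarithm of the anisotropy. We prove this law for fields made of independent random slabs, and show that their formula is asymptotically exact, including its numerical constant. The error estimate is uniform as the amplitude of the fluctuations tends to zero. The proof determines the homogenized matrix by closing the gap between two dual energies, one on closed $1$-forms and one on closed $2$-forms. It also gives the cumulative Batchelor spectrum with its exact constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a strongly magnetized plasma, heat travels much more easily along the magnetic field $B$ than across it. The equilibrium temperature solves
\begin{equation}\label{e.eq}
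\nabla\cdot(\a_\ep\nabla u)=0 \ \text{ in }\R^3,\qquad \a_\ep:=\frac{B\otimes B}{|B|^2}+\ep I,
\end{equation}
where $\ep>0$ is very small. If $B$ is stationary and ergodic and $\ep$ is fixed, then on large scales $\a_\ep$ may be replaced by a constant homogenized matrix $\ahom_\ep$, see~\cite{JKO}. The general theory does not describe this matrix in the degenerate limit $\ep\to0$.

Rechester and Rosenbluth~\cite{RR} considered a field whose lines wander about a mean direction with diffusivity $D$, and separate from each other at an exponential rate $\lambda$. In units where the transverse correlation length is one, they predicted that the conductivity across the mean direction is
\begin{equation}\label{e.RR}
\ahom_\ep^{\perp}\approx\frac{\lambda D}{\log(\lambda/\sqrt\ep)}\qquad\text{when }\sqrt\ep\ll\lambda.
\end{equation}
This formula is a basic estimate for heat losses in fusion devices, and its variants are used for conduction in clusters of galaxies. It rests on a scaling argument, and we know of no proof of it, even up to multiplicative constants. In this article we prove~\eqref{e.RR}, with its constant, for random fields which are renewed along the mean direction.

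We write points of $\R^3$ as $(x,z)\in\R^2\times\R$ and consider the divergence-free field
\begin{equation*}
B:=(b,1),\qquad b:=(-\partial_{x_2}\psi,\partial_{x_1}\psi),
\end{equation*}
where $\psi$ is a random measurable function of class $C^3$ in $x$. The field line through $(x,s)$ is the graph of $z\mapsto X_{s,z}(x)$, where $\partial_zX_{s,z}=b(X_{s,z},z)$ and $X_{s,s}=\id$. These maps preserve area. We set $F:=X_{0,1}$ and assume that, for some $\Lambda\geq1$ and some amplitude $\delta\in(0,1]$:
\begin{itemize}
\item[(H1)] the slabs $\psi_n:=\psi(\cdot,n+\cdot)|_{\R^2\times[0,1)}$, $n\in\Z$, are independent and have the same law, which is invariant under the translations of $\R^2$;
\item[(H2)] $|\nabla_x^j\psi|\leq\Lambda\delta$ for $0\leq j\leq3$;
\item[(H3)] $\E\big[(v\wedge\nabla F(0)v)^2\big]\geq\delta^2/\Lambda$ for every unit vector $v\in\R^2$.
\end{itemize}
No decorrelation in $x$ is required, and large amplitudes are covered by taking $\Lambda$ large. The field line diffusivity, the Lyapunov exponent and the parallel conductivity of a flux tube are
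\begin{equation*}
D:=\frac12\E[F(0)\otimes F(0)],\qquad
\lambda:=\lim_{n\to\infty}\frac1n\E\log\|\nabla X_{0,n}(0)\|,\qquad
\kappa:=\Big(\E\int_0^1|B(0,z)|^2\,\di z\Big)^{-1}.
\end{equation*}
Assumption (H3) only quantifies the requirement that $D$ be positive definite, see Remark~\ref{r.nondeg}. We denote by $\ahom_\ep^\perp$ the horizontal $2\times2$ block of $\ahom_\ep$.

\begin{theorem}[The Rechester--Rosenbluth law]\label{t.RR}
There exist constants $C(\Lambda),L_0(\Lambda)<\infty$ such that $\lambda$ and the eigenvalues of $D$ belong to $[\delta^2/C,C\delta^2]$ and, whenever $L:=\log(\lambda/\sqrt\ep)\geq L_0$,
\begin{equation}\label{e.main}
\Big(1-\frac CL\Big)\frac{\kappa\lambda}{L}\,D\ \leq\ \ahom_\ep^\perp\ \leq\ \Big(1+C\sqrt{\frac{\log L}{L}}\Big)\frac{\kappa\lambda}{L}\,D
\end{equation}
in the sense of symmetric matrices. In particular, $\log(1/\ep)\,\ahom_\ep^\perp\to2\kappa\lambda D$ as $\ep\to0$.
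\end{theorem}

Since $\kappa=1+O(\delta^2)$, the prediction~\eqref{e.RR} holds with prefactor one for the weak perturbations considered in~\cite{RR}, however $\delta$ and $\sqrt\ep/\lambda$ tend to zero. The uniformity in $\delta$ also gives the order of the conductivity for all values of the parameters.

\begin{theorem}[Crossover]\label{t.cross}
There exists a constant $C(\Lambda)<\infty$ such that, for every $\ep\in(0,1]$,
\begin{equation*}
\frac1C\Big(\ep+\frac{\delta^4}{\log(2+\delta^4/\ep)}\Big)I\leq\ahom_\ep^\perp\leq C\Big(\ep+\frac{\delta^4}{\log(2+\delta^4/\ep)}\Big)I.
\end{equation*}
\end{theorem}

Our third result is a by-product of the lower bound in~\eqref{e.main}. Fix a unit vector $e\in\R^2$ and regard $z$ as a time. The function $e\cdot X_{z,0}(x)$ is a passive scalar advected by $b$, with mean gradient $e$. Let $S_n$ be the spectral measure of its fluctuation $e\cdot(X_{n,0}-\id)$.

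\begin{theorem}[Batchelor spectrum]\label{t.Bat}
The measures $S_n$ increase to a limit $S_\infty$, and there exists a constant $C(\Lambda)<\infty$ such that, for every $K\geq1$,
\begin{equation*}
\Big|S_\infty(\{|k|\leq K\})-\frac{2\,e\cdot De}{\lambda}\log K\Big|\leq C.
\end{equation*}
\end{theorem}

\subsection{Related results}
The physical theory of transport in chaotic magnetic fields was developed in~\cite{RR}, by Kadomtsev and Pogutse~\cite{KP}, and by Krommes, Oberman and Kleva~\cite{KOK}. We refer to~\cite{Is} for a review and to~\cite{CC} for the astrophysical setting. In~\cite{HHP}, Helander, Hudson and Paul derived variational upper and lower bounds for anisotropic heat conduction. In~\cite{DGG}, Drivas, Ginsberg and Grayer studied the limit $\ep\to0$ rigorously for integrable and nearly integrable fields. For the related convection-diffusion equation, Fannjiang and Papanicolaou~\cite{FP1,FP2} used pairs of dual variational principles to find the asymptotics of effective diffusivities.

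A similar duality appears in the homogenization theory for differential forms of Dario~\cite{Da}, which builds on~\cite{AS,AKM}. There, the homogenized tensor is identified by showing that the gap is small between an energy on closed $r$-forms and the inverse energy on closed $(d-r)$-forms. Our setting corresponds to $d=3$ and $r=1$, where the two energies are those of the classical Dirichlet and Thomson principles. The estimates of~\cite{Da} degenerate with the ellipticity, so we close the gap by explicit constructions. Forms are well suited to this task because they remain closed when pulled back along field lines.

The $|k|^{-1}$ spectrum of a passive scalar was predicted by Batchelor~\cite{Ba}. Its cumulative version was proved up to multiplicative constants, for stochastic fluid models on the torus, by Bedrossian, Blumenthal and Punshon-Smith~\cite{BBP}. Their work, like the results on exponential mixing in~\cite{DKK,BCG}, uses the ergodicity of the two-point motion. We use instead the closed linear equation obeyed by the spectrum. That equation goes back to Kraichnan~\cite{Kr} for flows which are white in time, and is known in the physics literature for renewing flows~\cite{HV}. Our use of random matrix products follows Furstenberg and Le Page (see~\cite{BL}), and the supermartingale in Lemma~\ref{l.cont} is of the type introduced by Baxendale and Stroock~\cite{BS}.

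\subsection{Further outlook and conjecture}
The independence of the slabs is essential to our proof. We do not treat general mixing fields, deterministic chaotic fields, or fields without a mean direction. Within the present model, we expect that only the lower bound in~\eqref{e.main} has an error of the right size.

\begin{conjecture}
The upper bound in~\eqref{e.main} holds with the factor $1+C/L$.
\end{conjecture}

\subsection{Outline of the proof}
Transverse conduction is effective at wave numbers above $K:=\lambda/\sqrt\ep$. Two field lines at distance $1/K$ stay together over a height $L/\lambda$ in each direction.

For the upper bound, we let $u$ be the average of $e\cdot x$ over a piece of field line of height slightly less than $2L/\lambda$. This is a variational version of the argument of~\cite{RR}. The function $u$ is nearly constant on the scale $1/K$. Its derivative along the line is the mean slope of a random walk, and has variance close to $\lambda D/L$.

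For the lower bound, we build a closed $2$-form, that is, a heat flux. Each piece of field line carries a flux equal to its own displacement in the direction $e$. We continue this flux along the field in both directions. Stretching moves it to higher wave numbers, and once it is above $K$ it has a small primitive and can be closed off by a cheap transverse current. The cost is proportional to the lifetime of the flux. This lifetime is an exit time for a Markov chain on wave vectors, whose mean we estimate up to an additive constant. The two bounds then agree to leading order.

\subsection{Organization of the paper}
Section~\ref{s.lines} collects estimates on the field lines. Section~\ref{s.chain} studies the chain of wave vectors and proves Theorem~\ref{t.Bat}. The lower bound is proved in Section~\ref{s.dual}. Section~\ref{s.upper} proves the upper bound and Theorems~\ref{t.RR} and~\ref{t.cross}.

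\subsection{Convention for constants and exponents}
The letters $c$ and $C$ stand for positive constants whose values can change between occurrences. All constants and exponents depend only on $\Lambda$, unless another dependence is shown. In particular, they do not depend on $\delta$ or $\ep$.

\subsection{Notation}
The unit vector $e\in\R^2$ is fixed throughout. For $v,w\in\R^2$, we write $v\wedge w:=\det(v,w)$. We often use that $\|A^{-1}\|=\|A\|$ for $A\in SL_2(\R)$.

Horizontal translations $\tau_x$ act on the probability space. A field on the plane is \emph{stationary} if $f(x)=f(0)\circ\tau_x$, and we set $\|f\|_p:=\E[|f(0)|^p]^{1/p}$. If $\|f\|_2<\infty$, its spectral measure $S_f$ and its negative norm are defined by
\begin{equation*}
\E\big[f(y)\overline{f(0)}\big]=\int e^{ik\cdot y}S_f(\di k),\qquad \|f\|_{-1}^2:=\int|k|^{-2}S_f(\di k)\in[0,\infty].
\end{equation*}
Fourier multipliers act on stationary fields through the spectral theorem for $(\tau_x)$. They commute with the conditional expectation given any family of slabs. Two fields are \emph{uncorrelated} if $\E[f(y)\overline{g(0)}]=0$ for all $y$, and then $S_{f+g}=S_f+S_g$.

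A field on $\R^3$ is called stationary if it is covariant under $\R^2\times N\Z$, where $N$ is the integer fixed in Proposition~\ref{p.stretch}. Its mean is $\langle f\rangle:=N^{-1}\E\int_0^Nf(0,z)\,\di z$. The homogenized matrix is given by the standard formula~\cite{JKO}
\begin{equation}\label{e.var}
p\cdot\ahom_\ep p=\inf_\phi\big\langle(p+\nabla\phi)\cdot\a_\ep(p+\nabla\phi)\big\rangle,
\end{equation}
where $\phi$ ranges over the stationary fields with $\langle\phi^2+|\nabla\phi|^2\rangle<\infty$. By convexity, the infimum does not depend on $N$.

\section{Some results pertaining to field lines}\label{s.lines}

\subsection{The environment seen from a field line}
We write $V:=F-\id$. The \emph{reversed field} is the one associated with $-\psi(x,-z)$. Its flow is obtained by following the field lines downwards.

\begin{lemma}\label{l.basic}
The following statements hold.
\begin{enumerate}
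\item If $f$ is stationary, then $f(X_{s,t}(0))$ has the law of $f(0)$.
\item If $f$ is stationary and independent of a $\sigma$-algebra $\mathcal G$, and $Y$ is $\mathcal G$-measurable, then $f(Y+\cdot)$ has the law of $f$ and is independent of $\mathcal G$.
\item For each $x$, the recentered slabs $\psi_n(X_{0,n}(x)+\cdot,\cdot)$, $n\in\Z$, are independent copies of $\psi_0$.
\item The fields $V$, $\nabla V$, $\nabla^2V$ are centered and bounded by $C\delta$, and $c\delta^2I\leq D\leq C\delta^2I$.
\item The reversed field satisfies \textup{(H1)--(H3)} and has the same $D$, $\lambda$ and $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we average a bounded function of $f\circ X_{s,t}$ over a large ball, and use that $X_{s,t}$ preserves area and has bounded displacement. Statement (2) follows by conditioning on $\mathcal G$. By (2), we obtain independent copies of $\psi_0$ if we recenter the slabs $n\geq0$ at $X_{0,n}(x)$ and the slabs $n<0$ at $X_{0,n+1}(x)$. For $n<0$, moving the center to $X_{0,n}(x)$ is an operation on a single slab, which preserves its law by (1). This proves (3).

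The upper bounds in (4) follow from Gronwall's lemma. Derivatives of bounded stationary fields are centered. This applies to $\nabla V$, $\nabla^2V$ and $b$, so that $\E V(0)=\int_0^1\E\, b(X_{0,z}(0),z)\,\di z=0$ by (1). With $f:=v\wedge V$, assumption (H3) gives
\begin{equation*}
\delta^2/\Lambda\leq\|\partial_vf\|_2^2=-\E[f\,\partial_v^2f]\leq C\delta\|f\|_2,
\end{equation*}
which is the lower bound on $D$. Finally, by (1), the pair $(X_{n,0}(0),\nabla X_{n,0}(0))$ has the law of $(-X_{0,n}(0),\nabla X_{0,n}(0)^{-1})$. Since $v\wedge A^{-1}v=-v\wedge Av$ in $SL_2(\R)$, we obtain (5).
\end{proof}

\begin{lemma}\label{l.moments}
For $p\geq2$, $T\geq1$ and $|t-s|\leq T\delta^{-2}$, one has
\begin{equation}\label{e.moments}
\|X_{s,t}-\id\|_p+\|\nabla X_{s,t}\|_p+\|\nabla^2X_{s,t}\|_p\leq C(\Lambda,p,T).
\end{equation}
Moreover, $M_n:=\nabla X_{0,n}(0)$ satisfies $\E M_n=I$ and, for $n\geq\delta^{-2}$ and $|v|=1$,
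\begin{equation}\label{e.turn}
\E\big[(v\wedge M_nv)^2\big]\geq c.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_n:=\nabla^2X_{0,n}(0)$. By the chain rule and Lemma~\ref{l.basic}, the sequences $X_{0,n}(0)$, $M_n$ and $H_n$ are martingales. Their increments are bounded by $C\delta$, $C\delta\|M_n\|$ and $C\delta(|H_n|+\|M_n\|^2)$ respectively. Burkholder's inequality gives $\|Y_n-Y_0\|_p^2\leq C_p\sum_{j<n}\|Y_{j+1}-Y_j\|_p^2$ for any martingale $Y$. Together with Gronwall's lemma, this proves~\eqref{e.moments} for integers $s\leq t$. The other cases follow by composing with the flows across incomplete slabs and by reversal.

The same inequality gives $\|M_jv-v\|_2\leq C\delta\sqrt j$ for $j\leq\delta^{-2}$. By (H3),
\begin{equation*}
\|v\wedge(M_{j+1}-M_j)v\|_2\geq\delta\Lambda^{-1/2}-C\delta^2\sqrt j.
\end{equation*}
We sum the squares over $0\leq j<c\delta^{-2}$ to obtain~\eqref{e.turn}.
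\end{proof}

\subsection{Uniform stretching}
We use the following form of Furstenberg's theorem~\cite[Part A, Chapters II and III]{BL}. Let $A_1,A_2,\ldots$ be independent and identically distributed in $SL_2(\R)$, with $\E\log\|A_1\|<\infty$. Suppose that the closed group generated by the support of their law is not compact and preserves no finite nonempty set of lines. Then $n^{-1}\E\log|A_n\cdots A_1v|$ converges to a positive constant, uniformly over unit vectors $v$.

\begin{proposition}\label{p.stretch}
There exist an exponent $\gamma(\Lambda)\in(0,\frac14]$ and an integer $N\in[\delta^{-2},C\delta^{-2}]$ such that $\mu:=N\lambda$ belongs to $[1,C]$ and the following holds. Let $A$ be any of the matrices $M_N$, $M_N^{-1}$, or their transposes. Then, for $|v|=1$,
\begin{equation}\label{e.expand}
\E|Av|^2\geq1+c\qquad\text{and}\qquad\E|Av|^{-2\gamma}\leq1-\gamma.
\end{equation}
There also exists a function $\Phi_A$ on $\R^2\setminus\{0\}$ such that, for all $v\neq0$ and $|w|\leq|v|/2$,
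\begin{equation}\label{e.Phi}
\E\,\Phi_A(Av)=\Phi_A(v)+\mu,\qquad\big|\Phi_A(v)-\log|v|\big|\leq C,\qquad|\Phi_A(v+w)-\Phi_A(v)|\leq C\frac{|w|^\gamma}{|v|^\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
In $SL_2(\R)$, the transpose is conjugate to the inverse by a fixed rotation, so we only consider $A=M_N^{\pm1}$. The argument has two steps:
\begin{itemize}
\item In Step 1, we use compactness to find $N$ such that
\begin{equation}\label{e.log}
\inf_{|v|=1}\E\log|M_N^{\pm1}v|\geq1;
\end{equation}
\item In Step 2, we deduce~\eqref{e.expand} and construct $\Phi_A$.
\end{itemize}

\textit{Step 1.} Let $N_0:=\lceil\delta^{-2}\rceil$. We claim that~\eqref{e.log} holds for some $N=nN_0$ with $1\leq n\leq C$. If not, there is a sequence of fields, with the same $\Lambda$ and possibly different amplitudes, such that~\eqref{e.log} fails for the $i$th field for all $n\leq i$. By~\eqref{e.moments} and the Sobolev embedding, the maps $X_{0,N_0}$ are tight in $C^1_{\mathrm{loc}}$. Let $G$ be a subsequential limit in law. The law of $G-\id$ is translation invariant, $\det\nabla G=1$, and $G(0)$ and $\nabla G(0)$ have all moments. Moreover $\E\nabla G(0)=I$, and $\nabla G(0)$ satisfies~\eqref{e.turn}.

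We check that Furstenberg's theorem applies to $\nabla G(0)$. A compact group preserves a Euclidean norm. In that case $\E\nabla G(0)v=v$ would force $\nabla G(0)v=v$, contrary to~\eqref{e.turn}. Suppose next that $\nabla G(0)$ almost surely permutes a finite set of lines. By stationarity and continuity, so does $\nabla G(x)$ for every $x$, and the permutation does not depend on $x$. The event $E$ that it sends a given line $\ell$ to a given line $\ell'$ is therefore translation invariant. Thus $\E[(G(x)-x)\indc_E]$ does not depend on $x$, and $\E[\nabla G(0)\indc_E]=\P[E]I$. Applying this identity to a vector of $\ell$ shows that $\ell'=\ell$ if $\P[E]>0$. Every line of the set is then fixed, which again contradicts~\eqref{e.turn}.

The inverse of $\nabla G(0)$ generates the same group. Hence, for some $n$, the product $A'$ of $n$ independent copies of $\nabla G(0)$ satisfies $\inf_{|v|=1}\E\log|(A')^{\pm1}v|\geq2$. Now $M_{nN_0}$ is a product of $n$ independent copies of $M_{N_0}$. By uniform integrability and the compactness of the circle, it satisfies~\eqref{e.log} far along the subsequence. This is a contradiction.

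\smallskip
\textit{Step 2.} The first inequality in~\eqref{e.expand} follows from $\E A=I$ and~\eqref{e.turn}. Since $|\log|Av||\leq\log\|A\|$, a Taylor expansion and~\eqref{e.log} give $\E|Av|^{-2\gamma}\leq1-2\gamma+C\gamma^2$. This is the second inequality for small $\gamma$.

Equip the projective line with the distance $|v\wedge w|$ between unit vectors. The action of $A$ divides this distance by $|Av||Aw|$. By~\eqref{e.expand} and the Cauchy--Schwarz inequality, the operator $Pg(v):=\E g(Av/|Av|)$ multiplies the $\gamma$-H\"older seminorm by at most $1-\gamma$. The function $g(v):=\E\log|Av|$ is $C$-Lipschitz with values in $[1,C]$. Therefore $P^ng$ converges geometrically in $C^{0,\gamma}$ to a constant $\mu'\in[1,C]$, and
\begin{equation*}
\Phi_A(v):=\log|v|+\sum_{n\geq0}\big(P^ng(v/|v|)-\mu'\big)
\end{equation*}
satisfies~\eqref{e.Phi} with $\mu'$ in place of $\mu$. Iterating gives $\E\log|M_{nN}^{\pm1}v|=n\mu'+O(1)$ uniformly over $|v|=1$. For any invertible matrix $M$, the average of $\log|Mv|$ over the circle is $\log\|M\|+O(1)$. Hence $\mu'=N\lambda$.
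\end{proof}

From now on, the set $\R^2\times[mN,(m+1)N)$ is called \emph{block $m$}, and we write
\begin{equation*}
G_m:=X_{mN,(m+1)N},\qquad M:=\nabla G_0(0),\qquad\xi_m:=e\cdot(G_m-\id),\qquad\sigma^2:=\|\xi_0\|_2^2=2N\,e\cdot De.
\end{equation*}
The numbers $\sigma$, $\mu$ and $\kappa$ all belong to $[c,C]$. The same $N$ is used for the reversed field.

\section{Stationary forms and the chain of wave vectors}\label{s.chain}

\subsection{Primitives and pullbacks}
We identify a stationary field $f$ with the $2$-form $f\,\di x_1\wedge\di x_2$. If $\alpha$ is a square integrable stationary $1$-form with $\di\alpha=f$, then $S_f\leq|k|^2(S_{\alpha_1}+S_{\alpha_2})$. When $\|f\|_{-1}$ is finite, equality holds for the co-closed primitive $\alpha=\star\di\Delta^{-1}f$. Thus
\begin{equation}\label{e.prim}
\|f\|_{-1}=\inf\{\|\alpha\|_2\,:\,\alpha\text{ stationary},\ \di\alpha=f\}.
\end{equation}
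The co-closed primitive is centered, and depends on the same slabs as $f$.

For $k\neq0$, let $f_k(x):=e^{i(k\cdot x+\vartheta)}$, where $\vartheta$ is an independent uniform phase. This field is stationary on the enlarged probability space, and its spectral measure is the unit mass at $k$.

\begin{lemma}\label{l.pull}
If $0\leq n\leq N$ and $f$ is stationary and independent of $X_{0,n}$, then
\begin{equation}\label{e.pull}
\|f\circ X_{0,n}\|_{-1}\leq C\|f\|_{-1}.
\end{equation}
Moreover,
\begin{equation}\label{e.small}
\|f_k\circ F-f_k\|_{-1}\leq C\delta|k|,\qquad\|e\cdot V\|_{-1}\leq C\delta,\qquad\|\xi_0\|_{-1}\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be the co-closed primitive of $f$. Since $X_{0,n}$ preserves area, the pullback $X_{0,n}^*\alpha$ is a primitive of $f\circ X_{0,n}$. Its norm is at most $C\|\alpha\|_2$ by independence and~\eqref{e.moments}. This proves~\eqref{e.pull}.

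For a smooth function $f$ on the plane, the $2$-form $b\cdot\nabla f$ equals $\di\psi\wedge\di f=\di(\psi\,\di f)$. Therefore
\begin{equation*}
f\circ F-f=\di\int_0^1X_{0,z}^*\big(\psi(\cdot,z)\,\di f\big)\,\di z.
\end{equation*}
Taking $f=f_k$ and $f(x)=e\cdot x$ gives the first two bounds in~\eqref{e.small}. Finally, $\xi_0$ is the sum of the $N$ fields $(e\cdot(X_{j,j+1}-\id))\circ X_{0,j}$, $0\leq j<N$. Each is centered given the preceding slabs, so they are uncorrelated. By~\eqref{e.pull}, $\|\xi_0\|_{-1}^2\leq CN\delta^2\leq C$.
\end{proof}

\begin{remark}\label{r.nondeg}
Assume only (H1) and (H2). If $D$ is positive definite, then (H3) holds for some $\Lambda$. Otherwise, by compactness, there is a unit vector $v$ with $\nabla F(x)v=a(x)v$ for all $x$. The continuous function $a$ does not vanish, and it is positive because $V$ is bounded. In the basis $(v,v^\perp)$, the diagonal entries of $\nabla F$ are $a$ and $1/a$. Both have mean one, so $a=1$. Then $v^\perp\cdot V$ is constant in space. Its negative norm is finite by the second bound in~\eqref{e.small}, whose proof does not use (H3). Hence it vanishes, and $D$ is singular.

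If $\psi=\delta\Psi$ for a fixed field $\Psi$, then $v\wedge\nabla Fv=\delta\,\partial_v^2\int_0^1\Psi\,\di z+O(\delta^2)$. In this case (H3) holds with one $\Lambda$ for all small $\delta$, unless $\int_0^1\Psi\,\di z$ is almost surely constant along a fixed direction.
\end{remark}

\subsection{The transition kernel}
For $k\neq0$, we let $Q_n(k,\cdot)$ be the spectral measure of $f_k\circ X_{0,n}$. It is the probability measure characterized by
\begin{equation}\label{e.char}
\int e^{ik'\cdot y}Q_n(k,\di k')=\E\exp\big(ik\cdot(X_{0,n}(y)-X_{0,n}(0))\big).
\end{equation}
By~\eqref{e.pull}, it does not charge the origin for $n\leq N$. If $f$ is stationary and independent of $X_{0,n}$, and $S_f(\{0\})=0$, then conditioning on $X_{0,n}$ gives
\begin{equation}\label{e.evolve}
S_{f\circ X_{0,n}}=S_fQ_n.
\end{equation}
In particular, $Q_n=Q_1^n$. We set $Q:=Q_N$ and $W_s(k):=|k|^s$.

\begin{proposition}\label{p.Q}
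There exist $r_0,\beta\in(0,1)$ such that the following hold.
\begin{enumerate}
\item $(1+c)W_2\leq QW_2\leq CW_2$ and $QW_4\leq C(W_2+W_4)$.
\item $QW_{-2}\leq CW_{-2}$, and $QW_{-2}(k)\leq W_{-2}(k)-c$ if $|k|\leq r_0$.
\item Suppose that, for $v\neq0$ and $|w|\leq|v|/2$,
\begin{equation*}
|\varphi(v)|\leq|v|+|v|^{-1},\qquad|\varphi(v+w)-\varphi(v)|\leq(|v|+|v|^{-1})\,|w|^\gamma|v|^{-\gamma}.
\end{equation*}
Then, for $|k|\geq1$,
\begin{equation*}
\Big|\int\varphi\Big(\frac{k'}{|k|}\Big)Q(k,\di k')-\E\,\varphi\Big(\frac{M^Tk}{|k|}\Big)\Big|\leq C|k|^{-\beta}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1.} We have $QW_2(k)=\|\nabla(f_k\circ G_0)\|_2^2=\E|M^Tk|^2$ and $QW_4(k)=\|\nabla^2(f_k\circ G_0)\|_2^2$. So (1) follows from~\eqref{e.moments} and~\eqref{e.expand}.

\smallskip
\textit{Step 2.} By~\eqref{e.pull}, $Q_nW_{-2}\leq CW_{-2}$ for all $n\leq N$. Let $m:=\E e^{ik\cdot V(0)}$. The field $\tilde f:=f_k\circ F-mf_k$ is uncorrelated with $f_k$. Hence $Q_1(k,\cdot)$ is the sum of $S_{\tilde f}$ and of a mass $|m|^2$ at $k$, and
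\begin{equation*}
\|\tilde f\|_{-1}\leq\|f_k\circ F-f_k\|_{-1}\leq C\delta|k|.
\end{equation*}
If $V'$ is an independent copy of $V$ and $|k|\leq c$, Lemma~\ref{l.basic}(4) gives
\begin{equation*}
|m|^2=\E\cos\big(k\cdot(V(0)-V'(0))\big)\leq1-c\delta^2|k|^2.
\end{equation*}
Expanding $Q_1^N$ according to the first use of $S_{\tilde f}$, we obtain
\begin{equation*}
QW_{-2}(k)=|m|^{2N}|k|^{-2}+\sum_{j<N}|m|^{2j}\int Q_{N-1-j}W_{-2}\,\di S_{\tilde f}\leq|k|^{-2}-c+C|k|^2.
\end{equation*}
This proves (2).

\smallskip
\textit{Step 3.} Let $\nu$ be the law of $k'/|k|$ under $Q(k,\cdot)$, and $\nu'$ the law of $M^Tk/|k|$. Their moments of orders $2$ and $-2$ are at most $C$. By~\eqref{e.char}, Taylor's formula and~\eqref{e.moments}, their characteristic functions at $y$ differ by at most $C|y|^2/|k|$.

For $r\geq2$, we multiply $\varphi$ by a smooth cutoff equal to $1$ on $\{1/r\leq|v|\leq r\}$ and supported in $\{1/(2r)\leq|v|\leq2r\}$. This changes its integrals against $\nu$ and $\nu'$ by at most $C/r$. The product has $\gamma$-H\"older seminorm at most $Cr^2$ and $L^1$ norm at most $Cr^3$. Mollifying it on the scale $r^{-3/\gamma}$ changes it by at most $C/r$ uniformly. The resulting function $\varphi_r$ satisfies $\int|y|^2|\widehat{\varphi_r}(y)|\,\di y\leq Cr^{3+12/\gamma}$. By Fourier inversion,
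\begin{equation*}
\Big|\int\varphi\,\di\nu-\int\varphi\,\di\nu'\Big|\leq Cr^{-1}+Cr^{3+12/\gamma}|k|^{-1}.
\end{equation*}
We take $\beta:=(4+12/\gamma)^{-1}$ and $r:=2|k|^\beta$ to obtain (3).
\end{proof}

\subsection{The time spent below a given wave number}
Let $(\kk_j)_{j\geq0}$ be the Markov chain with kernel $Q$ and initial law $\sigma^{-2}S_{\xi_0}$. By~\eqref{e.moments} and~\eqref{e.small},
\begin{equation}\label{e.init}
\E\big[|\kk_0|^2+|\kk_0|^{-2}\big]\leq C.
\end{equation}

\begin{lemma}\label{l.shell}
The expected number of visits of the chain to $\{|k|\leq1\}$, and to each shell $\{2^i<|k|\leq2^{i+1}\}$ with $i\geq0$, is at most $C$.
\end{lemma}

\begin{proof}
\textit{Step 1. Escape to infinity.} By~\eqref{e.expand} and Proposition~\ref{p.Q}(3), there exists $\rho_0\in[1,C]$ such that $QW_{-2\gamma}(k)\leq W_{-2\gamma}(k)$ for $|k|\geq\rho_0$. For $\rho\geq\rho_0$, the sequence $\min(|\kk_j|^{-2\gamma},\rho^{-2\gamma})$ is then a supermartingale. So a chain started in $\{|k|>2\rho\}$ visits $\{|k|\leq\rho\}$ with probability at most $4^{-\gamma}$.

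\smallskip
\textit{Step 2. Exit from a ball.} Start the chain at any point of $\{|k|\leq\rho\}$. Let $T$ be the first time at which $|\kk_j|>2\rho$, and let $\Sigma_n:=\E\sum_{j<T\wedge n}|\kk_j|^2<\infty$. By Proposition~\ref{p.Q}(1), for each $a\geq2$,
\begin{equation*}
c\Sigma_n\leq\E|\kk_{T\wedge n}|^2\leq a^2\rho^2+\frac{\E\big[|\kk_T|^4\indc_{\{T\leq n\}}\big]}{a^2\rho^2}\leq a^2\rho^2+\frac{C\Sigma_n}{a^2}.
\end{equation*}
Choosing $a$ large gives $\Sigma_n\leq C\rho^2$. With Step 1 and the strong Markov property, we find, for any initial law,
\begin{equation*}
\E\sum_{j\geq0}|\kk_j|^2\indc_{\{|\kk_j|\leq\rho\}}\leq C\rho^2\qquad(\rho\geq\rho_0).
\end{equation*}
This bounds the number of visits to each shell and to $\{r_0<|k|\leq1\}$.

\smallskip
\textit{Step 3. Low wave numbers.} Summing Proposition~\ref{p.Q}(2) along the chain yields
\begin{equation*}
c\,\E\,\#\{j:|\kk_j|\leq r_0\}\leq\E|\kk_0|^{-2}+C\,\E\sum_{j\geq0}|\kk_j|^{-2}\indc_{\{|\kk_j|>r_0\}}.
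\end{equation*}
The right side is at most $C$ by~\eqref{e.init} and Step 2.
\end{proof}

\begin{proposition}\label{p.time}
For every $K\geq1$, one has $\big|\E\,\#\{j:|\kk_j|\leq K\}-\mu^{-1}\log K\big|\leq C$.
\end{proposition}

\begin{proof}
Let $\Phi:=\Phi_{M^T}$ and $f:=\min(\max(\Phi,0),\log K)$. We claim that
\begin{equation}\label{e.drift}
\big|Qf(k)-f(k)-\mu\indc_{\{|k|\leq K\}}\big|\leq C\min(1,|k|^{-\beta})+C\min\Big(\frac{|k|}K,\frac K{|k|}\Big).
\end{equation}
For $|k|<1$, this follows from $0\leq f\leq C+W_2$. For $|k|\geq1$, we apply Proposition~\ref{p.Q}(3) to a fixed multiple of $v\mapsto f(|k|v)-f(k)$. This replaces $Qf(k)$ by $\E f(M^Tk)$, up to an error $C|k|^{-\beta}$. Next, the identity
\begin{equation*}
f(M^Tk)-f(k)=\indc_{\{|k|\leq K\}}\big(\Phi(M^Tk)-\Phi(k)\big)
\end{equation*}
holds unless $C\|M\|\geq|k|$ or $C\|M\|\geq\max(|k|/K,K/|k|)$. Both sides are always bounded by $C+\log\|M\|$. Hence~\eqref{e.drift} follows from~\eqref{e.moments} and~\eqref{e.Phi}.

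By Lemma~\ref{l.shell}, the expected sum along the chain of the right side of~\eqref{e.drift} is at most $C$. The same lemma shows that $|\kk_j|\to\infty$ almost surely, so $\E f(\kk_j)\to\log K$. Finally, $0\leq\E f(\kk_0)\leq C$ by~\eqref{e.init}. Summing~\eqref{e.drift} along the chain gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.Bat}]
By reversal, we may consider $e\cdot(X_{0,n}-\id)$. We decompose it into $n$ uncorrelated terms as in Lemma~\ref{l.pull}. By~\eqref{e.evolve}, its spectral measure is $\sum_{j<n}S_{e\cdot V}Q_1^j$. This increases to $\sum_{j\geq0}S_{\xi_0}Q^j$. Since $\sigma^2/\mu=2\,e\cdot De/\lambda$, the theorem follows from Proposition~\ref{p.time}.
\end{proof}

\section{Duality and the lower bound}\label{s.dual}

In the rest of the article, we assume that $L\geq L_0$ and set $K:=\lambda/\sqrt\ep$, so that $L=\log K$.

We identify a vector field $j$ on $\R^3$ with the $2$-form obtained by contracting the volume form with $j$. Divergence-free fields correspond to closed forms. If $j$ is stationary, square integrable and closed, then $\langle j\cdot\nabla\phi\rangle=0$ for every $\phi$ in~\eqref{e.var}. For any decomposition $j=gB+h$, the Cauchy--Schwarz inequality therefore gives
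\begin{equation}\label{e.dual}
(p\cdot\langle j\rangle)^2\leq(p\cdot\ahom_\ep p)\,\big\langle g^2|B|^2+\ep^{-1}|h|^2\big\rangle.
\end{equation}
This is the half of the duality $\overline{\a^{-1}}=\ahom^{\,-1}$ of~\cite[Theorem 3]{Da} that we need.

\begin{proposition}\label{p.lower}
One has $e\cdot\ahom_\ep^\perp e\geq\kappa\lambda\,(e\cdot De)/(L+C)$.
\end{proposition}

\begin{proof}
There are three steps:
\begin{itemize}
\item In Step 1, we define the flux through the planes $\{z=mN\}$;
\item In Step 2, we extend it to a closed $2$-form on $\R^3$;
\item In Step 3, we compute the mean and the energy of this form.
\end{itemize}

\textit{Step 1.} Let $\Pi$ be the Fourier multiplier with symbol $\indc_{\{|k|\leq K\}}$. We define
\begin{equation*}
\theta_{m,0}:=\xi_m,\qquad\theta_{m,i}:=(\Pi\theta_{m+1,i-1})\circ G_m\quad(i\geq1),\qquad\theta_m^+:=\sum_{i\geq0}\theta_{m,i}.
\end{equation*}
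By induction, $\theta_{m,i}$ depends only on blocks $m,\ldots,m+i$, and is centered given all the blocks other than $m+i$. The terms of the series are thus uncorrelated. Let $T:=\min\{i:|\kk_i|>K\}$. By~\eqref{e.evolve}, the spectral measure of $\theta_{m,i}$ is $\sigma^2\,\P[\kk_i\in\cdot\,,\ i\leq T]$. Proposition~\ref{p.time} shows that the series converges in $L^2$. With $r_m^+:=(1-\Pi)\theta_m^+$, we obtain
\begin{equation}\label{e.theta}
\|\theta_m^+\|_2^2=\sigma^2(1+\E T)\leq\frac{\sigma^2L}{\mu}+C,\qquad\|r_m^+\|_{-1}^2=\sigma^2\,\E|\kk_T|^{-2}\leq\frac{C}{K^2}.
\end{equation}
The same construction for the reversed field, with the opposite sign, gives fields $\theta_m^-$ and $r_m^-$ which obey the same bounds. The fields $\theta_m^+$ and $\theta_m^-$ are centered. They depend on the blocks above and below the plane $\{z=mN\}$ respectively, and satisfy
\begin{equation}\label{e.rec}
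\theta_m^+=\xi_m+(\Pi\theta_{m+1}^+)\circ G_m,\qquad\theta_{m+1}^-\circ G_m=\xi_m+\Pi\theta_m^-.
\end{equation}
We let $\alpha_m^\pm$ be the co-closed primitive of $r_m^\pm$, so that $\|\alpha_m^\pm\|_2\leq C/K$.

\smallskip
\textit{Step 2.} We describe the form in block $0$; the other blocks are obtained by translation. Let $P^-(x,z):=X_{z,0}(x)$ and $P^+(x,z):=X_{z,N}(x)$ be the projections along field lines onto the two faces of the block. Both pull back the area form to the $2$-form $\Omega$ associated with $B$. Indeed, all three forms vanish when contracted with $B$, and they agree on horizontal planes. With $t:=z/N$, we set
\begin{equation*}
j:=\Big[(\xi_0+\Pi\theta_0^-)\circ P^-+(\Pi\theta_1^+)\circ P^+\Big]\Omega+\di\Big[(1-t)(P^-)^*\alpha_0^-+t\,(P^+)^*\alpha_1^+\Big].
\end{equation*}
The first term is a sum of pullbacks of $2$-forms on the plane, and the second is exact. Hence $j$ is closed inside the block. These identities hold for distributions, since $(P^\pm,z)$ are bi-Lipschitz coordinates. Expanding the derivative gives $j=gB+h$, where
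\begin{equation*}
g=\xi_0\circ P^-+g^-+g^+,\qquad g^-:=\big(\Pi\theta_0^-+(1-t)r_0^-\big)\circ P^-,\qquad g^+:=\big(\Pi\theta_1^++t\,r_1^+\big)\circ P^+,
\end{equation*}
and $h$ is the horizontal vector field associated with
\begin{equation*}
\frac1N\,\di z\wedge\big[(P^+)^*\alpha_1^+-(P^-)^*\alpha_0^-\big].
\end{equation*}
The vertical component of $j$ is $g$. By~\eqref{e.rec}, its traces are $\theta_0^++\theta_0^-$ at $z=0$ and $\theta_1^++\theta_1^-$ at $z=N$. The traces from adjacent blocks thus agree, and $j$ is closed on $\R^3$.

\smallskip
\textit{Step 3.} We fix a point of block $0$ and condition on that block. By Lemma~\ref{l.basic}(2), the variables $g^-$ and $g^+$ are independent and centered. Their variances are at most $\|\theta_0^-\|_2^2$ and $\|\theta_1^+\|_2^2$, because $\Pi$ is an orthogonal projection. In the same way, $\alpha_0^-\circ P^-$ and $\alpha_1^+\circ P^+$ are centered, with variances at most $C/K^2$.

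Only the term $\xi_0\circ P^-$ contributes to the mean of $j$. With $p:=(e,0)$, Lemma~\ref{l.basic}(1) gives
\begin{equation*}
p\cdot\langle j\rangle=\frac1N\,\E\Big[\xi_0(0)\int_0^Ne\cdot b(X_{0,z}(0),z)\,\di z\Big]=\frac{\sigma^2}{N}.
\end{equation*}
By~\eqref{e.theta} and~\eqref{e.moments},
\begin{equation*}
\langle g^2|B|^2\rangle\leq\frac{2\sigma^2L}{\kappa\mu}+C,\qquad\ep^{-1}\langle|h|^2\rangle\leq\frac{C}{\ep N^2K^2}=\frac C{\mu^2}.
\end{equation*}
We insert these estimates in~\eqref{e.dual} and conclude that
\begin{equation*}
e\cdot\ahom_\ep^\perp e\geq\frac{\kappa\mu\sigma^2}{2N^2(L+C)}=\frac{\kappa\lambda\,e\cdot De}{L+C}.\qedhere
\end{equation*}
\end{proof}

\section{Averaging along field lines and the upper bound}\label{s.upper}

\subsection{An approximate corrector}
The normalized resistance of a field line across block $m$ is
\begin{equation*}
R_m(x):=\frac\kappa N\int_{mN}^{(m+1)N}|B(X_{mN,z}(x),z)|^2\,\di z.
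\end{equation*}
It takes its values in $[c,C]$, has mean one, and satisfies $\|\nabla R_m\|_p\leq C(\Lambda,p)$. Along the field line through $(x,0)$, we set
\begin{equation*}
\hat\xi_j(x):=\xi_j(X_{0,jN}(x)),\qquad\hat R_j(x):=R_j(X_{0,jN}(x)).
\end{equation*}
For fixed $x$, the pairs $(\hat\xi_j,\hat R_j)_{j\in\Z}$ are independent and identically distributed, by Lemma~\ref{l.basic}(3). We let
\begin{equation*}
n:=\frac{L-C_0\sqrt{L\log L}}{\mu},\qquad w(s):=\frac{\max(n-s,0)}{2n}.
\end{equation*}
The constant $C_0$ is chosen in Lemma~\ref{l.cont}. We then take $L_0$ large enough that $cL\leq n\leq L$. We define
\begin{equation}\label{e.phi}
\phi_0:=\sum_{j\geq0}w(\hat R_0+\cdots+\hat R_{j-1})\,\hat\xi_j-\sum_{j<0}w(\hat R_{j+1}+\cdots+\hat R_{-1})\,\hat\xi_j,
\end{equation}
where empty sums are zero, and let $\phi_m$ be the corresponding field on the plane $\{z=mN\}$. Only indices $|j|\leq CL$ contribute, so $\|\phi_0\|_4\leq CL$.

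\begin{lemma}\label{l.incr}
The increment $Y:=\xi_0+\phi_1\circ G_0-\phi_0$ satisfies $\E[Y^2/R_0]\leq\sigma^2(n+C)/(2n^2)$.
\end{lemma}

\begin{proof}
For $j\neq0$, let $t_j$ be the sum of the $\hat R_i$ with $i$ strictly between $0$ and $j$. The coefficient of $\hat\xi_0$ in $Y$ is $1-2w(0)=0$, and
\begin{equation*}
Y=\sum_{j\neq0}\big(w(t_j)-w(t_j+R_0)\big)\hat\xi_j.
\end{equation*}
The coefficient of $\hat\xi_j$ depends only on $R_0$ and on the pairs with index strictly between $0$ and $j$. It is bounded by $R_0\indc_{\{t_j<n\}}/(2n)$. The terms are thus orthogonal given $R_0$, and
\begin{equation*}
\E[Y^2/R_0]\leq\frac{\sigma^2\,\E R_0}{4n^2}\,\E\,\#\{j\neq0:t_j<n\}.
\end{equation*}
By Wald's identity, the last expectation is at most $2(n+C)$.
\end{proof}

The next lemma shows that $\phi_0$ hardly varies on a scale slightly larger than $1/K$. We set $\eta:=L^2/K$.

\begin{lemma}\label{l.cont}
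If $C_0$ and $L_0$ are large enough, then $\|\phi_0(y+\cdot)-\phi_0\|_2\leq CL^{-2}$ for $|y|\leq\eta$.
\end{lemma}

\begin{proof}
By reversal, it suffices to treat the first sum in~\eqref{e.phi}, which we call $\phi^+$. Let $n':=\lceil n+C_1\sqrt{L\log L}\rceil$. By Hoeffding's inequality, we can choose $C_1$, independently of $C_0$, such that
\begin{equation}\label{e.hoeff}
\P\big[\hat R_0(x)+\cdots+\hat R_{n'-1}(x)<n\big]\leq L^{-12}\qquad\text{for each }x.
\end{equation}

\textit{Step 1.} Let $y\neq0$, $Z_j:=X_{0,jN}(y)-X_{0,jN}(0)$ and $\zeta:=L^{-1/\gamma}\leq L^{-4}$. We prove that
\begin{equation}\label{e.close}
\P\Big[\max_{j\leq n'}|Z_j|>\zeta\Big]\leq CL^{-12}.
\end{equation}
The sequence $(Z_j)$ is a Markov chain. From a point $v$, it moves to a point distributed as $G_0(v)-G_0(0)=Mv+v'$, where $\E|v'|^2\leq C|v|^4$ by Taylor's formula and~\eqref{e.moments}.

Let $s:=\sqrt{(\log L)/L}\leq\gamma$ and $f:=\exp(s\Phi_M)$, with $f(0):=0$. By~\eqref{e.Phi}, $f(v)$ is comparable to $|v|^s$. Moreover $|f(v+v')-f(v)|\leq C|v|^{s-\gamma}|v'|^\gamma$ for all $v\neq0$ and all $v'$; when $|v'|>|v|/2$, this follows from $s\leq\gamma$. The variable $\Phi_M(Mv)-\Phi_M(v)$ has mean $\mu$ and is bounded by $C+\log\|M\|$. It follows that
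\begin{equation*}
\E f(Mv+v')\leq\big(e^{s\mu+Cs^2}+C|v|^\gamma\big)f(v)\leq e^{s\mu+Cs^2}f(v)\qquad\text{if }|v|\leq\zeta,
\end{equation*}
where we used $\zeta^\gamma\leq s^2$ and enlarged $C$. By optional stopping, the probability in~\eqref{e.close} is at most
\begin{equation*}
C(\eta/\zeta)^s\exp\big(n'(s\mu+Cs^2)\big)\leq C\exp\big(-(C_0-C)\log L\big).
\end{equation*}
Here $C$ does not depend on $C_0$, so we can choose $C_0$ such that~\eqref{e.close} holds.

\smallskip
\textit{Step 2.} Let $E$ be the union of the event in~\eqref{e.close} and the events in~\eqref{e.hoeff} for $x=0$ and $x=y$. Its contribution to the $L^2$ norm of $\phi^+(y)-\phi^+(0)$ is at most $CL\,\P[E]^{1/4}\leq CL^{-2}$.

Outside $E$, only the indices $j<n'$ contribute, and $|\hat\xi_j(y)-\hat\xi_j(0)|\leq|Z_{j+1}|+|Z_j|\leq2\zeta$. Conditioning on the blocks below block $i$ gives
\begin{equation*}
\E\big[|\hat R_i(y)-\hat R_i(0)|^4\indc_{\{|Z_i|\leq\zeta\}}\big]\leq\zeta^4\|\nabla R_i\|_4^4\leq C\zeta^4.
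\end{equation*}
Since $w$ is $1/(2n)$-Lipschitz and $n'\leq Cn$, each term of $\phi^+(y)-\phi^+(0)$ has $L^2$ norm at most $C\zeta$ outside $E$. The total is at most $CL\zeta\leq CL^{-3}$.
\end{proof}

\subsection{The energy of the test function}

\begin{proposition}\label{p.upper}
One has $e\cdot\ahom_\ep^\perp e\leq(1+C/L)\,\kappa\lambda\,(e\cdot De)/(\mu n)$.
\end{proposition}

\begin{proof}
Let $\tilde\phi_m$ be the convolution of $\phi_m$ with a standard mollifier supported in the ball of radius $\eta$. Let $\tilde Y:=\xi_0+\tilde\phi_1\circ G_0-\tilde\phi_0$. By Lemmas~\ref{l.cont} and~\ref{l.basic}(1),
\begin{equation}\label{e.moll}
\|\tilde Y-Y\|_2\leq CL^{-2},\qquad\|\tilde Y\|_4\leq CL,\qquad\|\nabla\tilde\phi_m\|_4\leq CL/\eta=CK/L.
\end{equation}
We interpolate along field lines in proportion to resistance. In block $0$, we set
\begin{equation*}
u(X_{0,z}(x),z):=e\cdot x+\tilde\phi_0(x)+\chi(x,z)\tilde Y(x),\qquad\chi(x,z):=\frac{\kappa}{NR_0(x)}\int_0^z|B(X_{0,t}(x),t)|^2\,\di t,
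\end{equation*}
and we proceed likewise in the other blocks. Both traces of $u$ on $\{z=mN\}$ equal $e\cdot x+\tilde\phi_m$. Hence $u$ is locally Lipschitz, and $u-e\cdot x$ is stationary and square integrable.

Along a field line, $B\cdot\nabla u=\kappa|B|^2\tilde Y/(NR_0)$. By Lemmas~\ref{l.basic}(1) and~\ref{l.incr} and by~\eqref{e.moll},
\begin{equation}\label{e.par}
\Big\langle\frac{|B\cdot\nabla u|^2}{|B|^2}\Big\rangle=\frac{\kappa}{N^2}\,\E\Big[\frac{\tilde Y^2}{R_0}\Big]\leq\frac{\kappa\sigma^2}{2nN^2}\Big(1+\frac CL\Big)=\frac{\kappa\lambda\,e\cdot De}{\mu n}\Big(1+\frac CL\Big).
\end{equation}
By~\eqref{e.moments}, all the moments of $(\nabla X_{0,z})^{-1}$, $\nabla G_0$ and $\nabla_x\chi$ are bounded. We differentiate the definition of $u$ in $x$, and use~\eqref{e.moll} and H\"older's inequality, to get $\langle|\nabla_xu|^2\rangle\leq CK^2/L^2$. Since $\partial_zu=B\cdot\nabla u-b\cdot\nabla_xu$, the same bound holds for the full gradient. Thus
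\begin{equation*}
\ep\langle|\nabla u|^2\rangle\leq C\lambda^2/L^2.
\end{equation*}
As $e\cdot De\geq c\lambda$, this is at most $C/L$ times the right side of~\eqref{e.par}. The result follows from~\eqref{e.var}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.RR}]
The bounds on $D$ and $\lambda$ are in Lemma~\ref{l.basic} and Proposition~\ref{p.stretch}. Since $\mu n=L-C_0\sqrt{L\log L}$ and $e$ is arbitrary, Propositions~\ref{p.lower} and~\ref{p.upper} give~\eqref{e.main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cross}]
Let $\ep_0:=\lambda^2\exp(-2L_0)$, which is comparable to $\delta^4$. For $\ep\leq\ep_0$, the statement follows from Theorem~\ref{t.RR}. For $\ep\geq\ep_0$, we have $\ep I\leq\a_\ep\leq(\ep/\ep_0)\a_{\ep_0}$. By~\eqref{e.var} and Theorem~\ref{t.RR} at $\ep_0$, this gives $\ep I\leq\ahom_\ep^\perp\leq C\ep I$, which is the claim in that range.
\end{proof}

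\end{document}
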